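\documentclass[oneside,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}

\begin{document}
\title{\bf Two Bose Gases in a Box:\\ A Rigorous Derivation of Phase Separation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gross-Pitaevskii theory predicts that two species of repelling bosons separate
at zero temperature if their scattering lengths satisfy
$a_{12}^2>a_{11}a_{22}$. We prove this for the many-body Schr\"odinger
Hamiltonian in three dimensions, in the thermodynamic limit at all sufficiently
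small fixed densities. The separation is complete: the energy density equals,
with no error term, that of two pure gases at a common pressure. The condition
on the scattering lengths is sharp.
\end{abstract}

\section{Introduction}

Two Bose condensates in the same container may either mix or repel each other
into separate regions, and the change from one behavior to the other has been
observed \cite{PPW}. The accepted criterion for separation,
$a_{12}^2>a_{11}a_{22}$, comes from the two-component Gross-Pitaevskii (GP)
functional \cite{HS,T,AC}. The segregation of GP minimizers is well understood
\cite{AR,GM}, and the functional has been derived for trapped mixtures in the
limit where $Na$ is fixed \cite{MNO}. For a gas of fixed density in infinite
volume there are asymptotic expansions of the energy, both for one species
\cite{dyson,LY,FS,BBCOS} and for miscible mixtures \cite{Ol}. No such expansion
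can establish phase separation, however. An error proportional to the volume,
no matter how small, may hide a dissolved minority component or a pattern of
large domains. To our knowledge the question has been settled only when the two
species have the same potential and $v_{11}=v_{22}\le v_{12}$, where it reduces
to positivity of the ground state (cf.\ \cite{EL}). Here we settle it without
any symmetry between the potentials.

We consider $N_1$ bosons of species 1 and $N_2$ of species 2 on a cubic torus
$\Lambda$ of side $L$, with Hamiltonian
\begin{equation}\label{ham}
H=-\sum_k\nabla_k^2+\sum_{k<l}v_{\sigma(k)\sigma(l)}(x_k-x_l).
\end{equation}
Here $\sigma(k)$ is the species of particle $k$, and $\hbar=2m=1$. The
potentials $v_{11}$, $v_{22}$ and $v_{12}=v_{21}$ are nonnegative, radial,
bounded, not zero almost everywhere, and vanish for $|x|>R$. The scattering
length $a_{ij}$ is defined by the solution of $-2\nabla^2f+v_{ij}f=0$ that
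equals $1-a_{ij}/|x|$ for $|x|>R$. We put
\begin{equation}
g_{ij}=8\pi a_{ij},\qquad \gamma=a_{12}/\sqrt{a_{11}a_{22}}.
\end{equation}
The ground state energy is denoted by $E(N_1,N_2)$. By positivity it does not
change if the symmetry requirement on the wave function is dropped, a fact we
use freely, also for Neumann problems.

For chemical potentials $\mu_1,\mu_2$ the pure gases have the grand canonical
energies
\[
G_1=\min_N\{E(N,0)-\mu_1N\},\qquad G_2=\min_N\{E(0,N)-\mu_2N\}.
\]
Their {\bf energy densities} $e_i(\rho)$ exist in the thermodynamic limit, are
convex, and are the same for periodic and Dirichlet boxes. Moreover,
$-G_i/L^3$ tends to the {\bf pressure}
$p_i(\mu_i)=\sup_\rho\{\mu_i\rho-e_i(\rho)\}$ \cite{Ru,Ro}. At low density
$e_i(\rho)\approx\half g_{ii}\rho^2$, and hence
$p_i(\mu)\approx\mu^2/2g_{ii}$ \cite{LY,LSY}.

\begin{thm}[Dilute ground states contain only one species]\label{thm1}
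Let $\gamma>1$. There are constants $\mu_0,C_0>0$, depending only on the
potentials, such that for $0<\mu_1,\mu_2\le\mu_0$ and
$L\ge C_0\max\{\mu_1,\mu_2\}^{-1/2}$
\begin{equation}
E(N_1,N_2)-\mu_1N_1-\mu_2N_2>\min\{G_1,G_2\}\quad\text{for all }N_1,N_2\ge1.
\end{equation}
In particular, the pressure of the mixture is $\max\{p_1(\mu_1),p_2(\mu_2)\}$.
\end{thm}

There is thus a first order transition on the curve $p_1=p_2$, where each
density jumps between zero and a positive value. To describe the situation at
fixed particle numbers, let $\M_d$ be the volume of the set of points that have
a particle of each species within distance $d$.

\begin{thm}[Phase separation at fixed density]\label{thm2}
Let $\gamma>1$ and let $\rho_1,\rho_2>0$ be small enough. If $L\to\infty$ and
$N_i/L^3\to\rho_i$, then
\begin{equation}\label{hull}
\lim\frac{E(N_1,N_2)}{L^3}=\min_{0<\alpha<1}
\Big\{\alpha\,e_1\Big(\frac{\rho_1}{\alpha}\Big)
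+(1-\alpha)\,e_2\Big(\frac{\rho_2}{1-\alpha}\Big)\Big\},
\end{equation}
and in the ground state $\langle\M_d\rangle/L^3\to0$ for every $d<\infty$.

If $\gamma<1$, on the other hand, $\limsup E(N_1,N_2)/L^3$ is strictly smaller
than the right side of \eqref{hull} when the ratio $\rho_1/\rho_2$ is fixed
and the densities are small enough.
\end{thm}

Formula \eqref{hull} is an identity, and its right side does not involve
$v_{12}$. Every expansion of the energy of a pure gas therefore carries over to
the immiscible mixture.

Our method grows out of the derivation of the GP functional by Lieb, Seiringer
and Yngvason \cite{LSY}. They use the GP equation to exchange the external
potential for the GP density, divide space into Neumann boxes, and obtain the
density from the energy by varying the potential. We run this argument in the
opposite direction. We prescribe a density, let the GP equation define the
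potential, and integrate the variation of the energy. This shows in Section 3
that a Neumann wall changes the {\it true} energy of a pure gas by much less
than the tension of an interface, whatever its shape and however large the
system. The necessary control of the density is proved in Appendix A. In
Section 4 we place Neumann walls only where the two species meet. The errors
are then proportional to the number of such places, and each place gains more
energy than it loses. We begin with the facts needed from GP theory.

\section{The Gross-Pitaevskii Description}

Put $\bar\mu=\max_i\mu_i/\sqrt{g_{ii}}$. We choose a unit of length $\ell$ such
that $L/\ell$ is an integer $\ge5$ and
\begin{equation}
\nu=\ell^2\bar\mu\in[\nu_0,2\nu_0],
\end{equation}
where $\nu_0$ is a small constant to be fixed in Section 4. This is possible if
$C_0$ is large, and $\ell\to\infty$ as $\bar\mu\to0$. {\it From now on we use
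this unit.} The potentials become $v^\ell(x)=\ell^2v(\ell x)$, with scattering
lengths $a_{ij}/\ell$. The rescaled torus and chemical potentials are again
called $\Lambda$ and $\mu_i$, so that $\max_i\mu_i/\sqrt{g_{ii}}=\nu$. Until
Section 4.4 we assume that
\begin{equation}\label{range}
\nu/2\le\mu_i/\sqrt{g_{ii}}\le\nu,\qquad i=1,2.
\end{equation}
The symbol $o(\cdot)$ refers to $\ell\to\infty$ with $\nu_0$ fixed, and is
always uniform in the size of $\Lambda$ and in the domains considered.

The torus is divided into unit cubes, called {\bf cells}. A {\bf domain} $D$ is
the interior of a union of closed cells; it need not be connected. Its volume
is $|D|$, and $|\partial D|$ is the number of faces in its boundary. The
Hamiltonian in $D$ with Neumann conditions, defined by its quadratic form on
$H^1$, is called $H_D$.

For $n_1$ and $n_2$ particles in a cube $B$ put
$t_i=\sqrt{g_{ii}}\,n_i/(\ell\nu|B|)$. The GP energy of the homogeneous state
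satisfies
\begin{equation}\label{gpW}
\frac{1}{2\ell|B|}\sum_{i,j}g_{ij}n_in_j-\nu\sum_i\sqrt{g_{ii}}\,n_i
=\ell\nu^2|B|\big(W(t_1,t_2)-\half\big),
\end{equation}
where
\begin{equation}
W(t_1,t_2)=\half(t_1+t_2-1)^2+(\gamma-1)t_1t_2 .
\end{equation}
For $\gamma>1$ and $t_i\ge0$ this is nonnegative, and it vanishes only at the
pure states $(1,0)$ and $(0,1)$.

We turn to a single species and drop the indices. Given $A>0$, call a function
$\phi$ {\bf admissible} for $D$ if $\phi\ge1/A$, $\|\phi\|_{C^3}\le A$, and
$\nabla\phi=0$ on $\partial D$. It solves the GP equation
\begin{equation}\label{gp}
-\nabla^2\psi+w_\phi\psi+g|\psi|^2\psi=0
\qquad\text{with}\qquad w_\phi=\frac{\nabla^2\phi}{\phi}-g\phi^2 .
\end{equation}
The chemical potential is included in $w_\phi$. Solutions of \eqref{gp} are
understood in the weak sense with Neumann conditions, i.e., the test functions
are all $H^1(D)$ functions of bounded support. In the next lemma $D$ may also
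be an infinite union of cells in $\R^3$.

\begin{lem}[Uniqueness]\label{liou}
Let $\psi$ solve \eqref{gp}, with
$\int_De^{-\kappa|x|}(|\nabla\psi|^2+|\psi|^4)<\infty$ for all $\kappa>0$. Then
$|\psi|\le\phi$. If $\psi\ge0$ on a connected component $\Omega$ of $D$, then
either $\psi=0$ or $\psi=\phi$ on $\Omega$.
\end{lem}

\begin{proof}
The substitution $\psi=\phi u$ removes the potential:
\[
-\nabla\cdot(\phi^2\nabla u)=g\phi^4(1-|u|^2)u.
\]
Let $\chi=e^{-\kappa|x|}$ with $\kappa^2<g\inf\phi^2$. Testing with
$\chi^2\bar u\,(|u|-1)_+/|u|$ and completing a square gives
\[
2g\int\phi^4\chi^2(|u|-1)_+^2\le\kappa^2\int\phi^2\chi^2(|u|-1)_+^2 ,
\]
so $|u|\le1$. If $u\ge0$ on $\Omega$, the strong maximum principle shows that
$u=0$ or $u>0$ there. In the second case we test, in the manner of \cite{BO},
with $\chi^2F(u)$ on $\Omega$, where $F(u)=(1-u)/(u+\eps)$. Since $F'<0$ and
$F^2/|F'|\le(1-u)^2$,
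\[
g\int_\Omega\phi^4\chi^2(1-u)^2\frac{u}{u+\eps}
\le\kappa^2\int_\Omega\phi^2\chi^2(1-u)^2 .
\]
Letting $\eps\to0$ we find $u=1$.
\end{proof}

\section{Upper Bounds}

\subsection{Upper bound for the energy}

\begin{lem}[The homogeneous mixture]\label{upper}
For $N_1+N_2\le{\rm const.}\,\ell|\Lambda|$ and any $\gamma$,
\begin{equation}
E(N_1,N_2)\le\frac{1+o(1)}{2\ell|\Lambda|}\sum_{i,j}g_{ij}N_iN_j .
\end{equation}
\end{lem}

\begin{proof}
We insert particles one at a time, as in \cite[Theorem 3.2]{LSY}. Let $f_{ij}$
be the scattering solution of $v_{ij}^\ell$, normalized to 1 at radius
$r=\ell^{-1/3}$ and continued by 1. Then $0\le f_{ij}\le1$ and
\[
\int(2|\nabla f_{ij}|^2+v^\ell_{ij}f_{ij}^2)=(1+o(1))\frac{g_{ij}}{\ell},
\qquad \int(1-f_{ij}^2)\le\frac{Cr^2}{\ell}.
\]
To add a particle of species $i$ at $y$, multiply the ground state $\Psi$ by
$F=\min_kf_{i\sigma(k)}(y-x_k)$. By the eigenvalue equation the energy
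increases by at most
\[
\frac{\int|\Psi|^2\sum_k(2|\nabla f_{i\sigma(k)}|^2
+v^\ell_{i\sigma(k)}f_{i\sigma(k)}^2)(y-x_k)}
{\int|\Psi|^2\big(1-\sum_k(1-f_{i\sigma(k)}^2)(y-x_k)\big)}
\le\frac{1+o(1)}{\ell|\Lambda|}\sum_jg_{ij}N_j .
\]
Summing over the insertions gives the claim.
\end{proof}

We denote the larger of the two pure pressures in finite volume by
\begin{equation}\label{P}
P=-\min\{G_1,G_2\}/|\Lambda|.\qquad\text{By Lemma \ref{upper},}\quad
P\ge\half\ell\nu^2-o(\ell).
\end{equation}

\subsection{Upper bound for the effect of a Neumann wall}

In this subsection there is one species. For a bounded function $w$ let
$G(D,w)$ be the lowest energy of $H_D+\sum_kw(x_k)$, minimized also over the
particle number, and write $G(D)=G(D,-\mu)$. The minimum is attained by a
nonnegative symmetric wave function with a definite particle number. Let $\rho$
be the density of such a minimizer.

\begin{thm}[The local density is the GP density]\label{local}
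Fix $A$. If $\phi$ is admissible and $w=w_\phi$, then
\begin{equation}
\int_Q|\rho-\ell\phi^2|=o(\ell),
\end{equation}
uniformly in $\Lambda$, $D$, $\phi$, the minimizer, and the cell $Q\subset D$.
\end{thm}

The proof is given in Appendix A. The point is that the estimate holds in every
single cell of an arbitrarily large system, although the energy is known only
up to errors proportional to the volume.

\begin{thm}[Neumann walls have negligible energy]\label{wall}
For every domain $D$
\begin{equation}\label{walleq}
G(D)\ge\frac{|D|}{|\Lambda|}\,G(\Lambda)-o(\ell)\,|\partial D| .
\end{equation}
\end{thm}

\begin{proof}
Let $D'$ be the complementary domain, and put
\[
\Delta(w)=G(\Lambda,w)-G(D,w)-G(D',w).
\]
We first show that $\Delta(-\mu)\le o(\ell)|\partial D|$.

Choose a smooth function $0\le\vartheta\le1$, with derivatives bounded
independently of $D$, that equals 1 within distance $1/4$ of $\partial D$ and 0
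beyond distance $1/2$. For $0\le\tau\le1-\eps$ let
\[
\phi_\tau=\sqrt{\mu/g}\,(1-\tau\vartheta),\qquad w_\tau=w_{\phi_\tau}.
\]
Then $w_0=-\mu$, and $\phi_\tau$ is admissible for $\Lambda$, $D$ and $D'$,
with $A$ depending on $\eps$. The three energies in $\Delta(w_\tau)$ are
Lipschitz in $\tau$. By the Feynman-Hellmann principle their derivatives are
$\int\rho\,\partial_\tau w_\tau$ for almost every $\tau$, with the respective
densities. The function $\partial_\tau w_\tau$ is bounded and supported in at
most $C|\partial D|$ cells. By Theorem \ref{local} the leading terms
$\ell\int\phi_\tau^2\,\partial_\tau w_\tau$ cancel, and
\begin{equation}\label{fh}
|\Delta(w_0)-\Delta(w_{1-\eps})|\le o(\ell)|\partial D| .
\end{equation}

For $w=w_{1-\eps}$ few particles are left near the wall, and we can afford to
remove them by Fock space localization (cf.\ \cite{Le}). Take
$\chi^2+\tilde\chi^2=1$ with bounded gradients, $\chi=0$ within distance $1/8$
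of $\partial D$, and $\chi=1$ beyond distance $1/4$. If $\Psi$ is the minimizer
in $D$ and $S$ is a set of particles, put
$\Psi_S=\prod_{k\in S}\chi(x_k)\prod_{k\notin S}\tilde\chi(x_k)\Psi$, so that
$\sum_S\|\Psi_S\|^2=1$. Regard the particles outside $S$ as parameters, and
drop their kinetic energy and interactions. The IMS formula then shows that the
grand canonical Dirichlet energy of the part of $D$ at distance $>1/8$ from
$\partial D$ is at most
\[
G(D,w)+\int\big(|\nabla\chi|^2+|\nabla\tilde\chi|^2+|w|\tilde\chi^2\big)\rho
\le G(D,w)+(C\eps^2\ell+o(\ell))|\partial D| .
\]
Here we used Theorem \ref{local} again. The same holds for $D'$. The two
Dirichlet regions do not interact, so the product of their minimizers is a
trial state in $\Lambda$. Hence
$\Delta(w_{1-\eps})\le(C\eps^2\ell+o(\ell))|\partial D|$. Since $\eps$ is
arbitrary, \eqref{fh} gives the assertion about $\Delta(-\mu)$.

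Finally, the minimizer $\Psi$ on the torus is translation invariant, being the
unique positive ground state for its particle number. Therefore
\[
\frac{|D'|}{|\Lambda|}G(\Lambda)=\sum_k\int1_{D'}(x_k)
\Big(|\nabla_k\Psi|^2+\Big[\half\sum_{l\ne k}v^\ell(x_k-x_l)-\mu\Big]\Psi^2\Big)
\ge G(D'),
\]
where in the last step we dropped the interactions with particles outside
$D'$. This and the bound on $\Delta(-\mu)$ give \eqref{walleq}.
\end{proof}

\section{Lower Bounds}

In this section $\gamma>1$, unless the contrary is stated. We fix $\delta>0$
such that
\begin{equation}\label{delta}
\delta\sqrt{g_{ii}}\le\min\{1/8,(\gamma-1)/\gamma^2\},\qquad\text{and put}\quad
K=\lfloor\delta\ell\nu\rfloor .
\end{equation}
A species will be regarded as a minority in a cell if it has at most $K$
particles there. The remaining constants are chosen in this order: first $\eps$
in Lemma \ref{box}, small depending on $\delta$; then $\nu_0$ small; then
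$\ell$ large. Constants $c,C>0$ do not depend on these three choices.

\subsection{The homogeneous case}

\begin{lem}[Energy in a small box]\label{box}
Let $\eps>0$, and let $E_B(n_1,n_2)$ be the Neumann ground state energy in a
cube $B$ of side 1 or 3. If $\nu_0$ is small enough and $\ell$ is large enough,
then for all $n_1,n_2$
\begin{equation}\label{box1}
E_B(n_1,n_2)-\nu\sum_i\sqrt{g_{ii}}\,n_i
\ge\ell\nu^2|B|\big(\min\{W(t_1,t_2),1\}-\half-\eps\big).
\end{equation}
If $v_{22}$ is replaced by zero and $t_2\le(\gamma-1)/\gamma^2$, the left side
is at least
\begin{equation}\label{box2}
\ell\nu^2|B|\big(\half(\gamma-1)t_2-\half-\eps\big).
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $t_1+t_2\le18$, so that $n=n_1+n_2\le C\ell\nu$. We may
assume $n\ge2$. Dyson's lemma \cite{dyson,LY} states that
\[
\int_{\mathcal S}\big(|\nabla\psi|^2+\half v|\psi|^2\big)
\ge a\int_{\mathcal S}U|\psi|^2
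\]
if $\mathcal S$ is star-shaped about 0, $v\ge0$ has scattering length $a$, and
$U\ge0$ is radial, vanishes within the range of $v$, and has $\int U=4\pi$. Let
$U$ be constant on the shell $R/\ell<|x|<r$ and zero elsewhere, where
$r=\theta n^{-1/3}$ and $\theta$ is small. We apply the lemma to each particle
in the Voronoi cells of the others, and obtain
\[
H_B\ge X=\ell^{-1}\sum_ka_{\sigma(k)\sigma(k')}\,U(x_k-x_{k'}),
\]
where $k'$ is the nearest neighbor of $k$. For independent uniformly
distributed points the mean of $X$ satisfies
\[
\bar X\ge\frac{1-Cr-Cnr^3}{2\ell|B|}\Big(\sum_{i,j}g_{ij}n_in_j-Cn\Big).
\]

A point is the nearest neighbor of at most 12 others, so moving one point
changes $X$ by at most $q=C/(\ell r^3)$. The bounded differences inequality
\cite[Theorem 6.2]{BLM}, in its exponential form, says that the mean of
$e^{\lambda(\bar X-X)}$ is at most $e^{\lambda^2nq^2/8}$. By the logarithmic
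Sobolev inequality on a cube, whose constant does not depend on the dimension
\cite{BGL}, the entropy of $|\Psi|^2$ relative to the uniform distribution is
at most $C\langle T\rangle$, where $T$ is the kinetic energy. The Gibbs
variational principle with $\lambda=C/\theta$ now gives
$\bar X-\langle X\rangle\le\theta\langle T\rangle+Cnq^2/\theta$. Since
$H_B\ge\theta T+(1-\theta)X$,
\[
E_B\ge\frac1{2\ell|B|}\sum_{i,j}g_{ij}n_in_j
-C\Big(\theta+\frac{\nu}{\theta^7}\Big)\frac{n^2}{\ell}-\frac{Cn}{\ell}.
\]
Choosing $\theta$, $\nu_0$ and $\ell$ in turn and using \eqref{gpW}, we get
\eqref{box1} with $W$ in place of $\min\{W,1\}$. If $v_{22}=0$, then $W$ is
replaced by
\[
W-\half t_2^2\ge(\gamma-1)t_2-\half\gamma^2t_2^2\ge\half(\gamma-1)t_2 ,
\]
and this gives \eqref{box2}.

If $t_1+t_2>17$, divide the particles into groups with $8\le t_1+t_2\le17$ and
drop the interaction between the groups. Each group contributes more than
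$\ell\nu^2|B|$ to the left side of \eqref{box1}. In the case $v_{22}=0$ and
$t_1>17$ we apply this to species 1 alone. Species 2 then contributes at least
$-\ell\nu^2|B|t_2$, and $t_2\le1/4$.
\end{proof}

\subsection{A pure gas with impurities}

The error in Theorem \ref{wall} is far larger than the energy of one particle,
so it cannot be afforded around a single impurity. H\"older's inequality
overcomes this by replacing one impurity with $K$ copies.

\begin{lem}[Each impurity costs energy]\label{imp}
On wave functions in $D$ that vanish whenever some cell contains more than $K$
particles of species 2,
\begin{equation}
H_D-\mu_1N_1-\mu_2N_2\ge-P|D|-o(\ell)|\partial D|+c\nu N_2 .
\end{equation}
The same holds with the species interchanged.
\end{lem}

\begin{proof}
Drop $v_{22}$, and confine each particle of species 2 to its cell by Neumann
conditions. Species 1 still moves in all of $D$. Fix $N_1$, and let
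$\mathcal E(m)$ be the lowest energy, including the chemical potentials, with
$m_z\le K$ impurities in cell $z$. With $S_k=\{z:m_z\ge k\}$ we claim that
\begin{equation}\label{holder}
\mathcal E(m)\ge\frac1K\sum_{k=1}^K\mathcal E(K1_{S_k}).
\end{equation}
The chemical potentials contribute equally to both sides, so we may ignore
them. Call the remaining Hamiltonian $H_m$. The Trotter approximation to
$\langle1,e^{-\beta H_m}1\rangle$ is an integral over discrete paths with
nonnegative weights. Given the paths $\omega$ of species 1, the impurities are
independent. The integral thus has the form
$\int d\pi(\omega)\prod_zY_z(\omega)^{m_z}$, with a positive measure $\pi$ and
functions $Y_z\ge0$ that do not depend on $m$. By H\"older's inequality
\[
\int d\pi\prod_{k=1}^K\prod_{z\in S_k}Y_z
\le\prod_{k=1}^K\Big(\int d\pi\prod_{z\in S_k}Y_z^K\Big)^{1/K}.
\]
We take the Trotter limit and then let $\beta\to\infty$. Since $H_m$ has a
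nonnegative ground state, \eqref{holder} follows.

To estimate $\mathcal E(K1_S)$, cut out the cells of $S$ by Neumann conditions.
The remaining domain contains only species 1. By Theorem \ref{wall} its energy
is at least
\[
-P(|D|-|S|)-o(\ell)(|\partial D|+6|S|).
\]
By \eqref{box2}, \eqref{delta} and \eqref{P}, each cell of $S$ contributes at
least
\[
-P+\half(\gamma-1)\sqrt{g_{22}}\,\nu K-\eps\ell\nu^2-o(\ell).
\]
For $\eps$ small compared with $\delta$, therefore,
$\mathcal E(K1_S)\ge-P|D|-o(\ell)|\partial D|+c\nu K|S|$. Insert this in
\eqref{holder} and use $\sum_k|S_k|=N_2$.
\end{proof}

\subsection{The lower bound for the mixture}

\begin{thm}[Lower bound for the energy]\label{lower}
For suitable $\nu_0$, all large $\ell$ and every $d$ there is a $c_d>0$,
independent of $\Lambda$, such that for all $N_1,N_2\ge1$
\begin{equation}\label{lowereq}
H-\mu_1N_1-\mu_2N_2\ge-P|\Lambda|+c_d(1+\M_d).
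\end{equation}
\end{thm}

\begin{proof}
We shall label each cell according to the species that occupies it. The
labeling must be done with care. A pure gas has spontaneous holes, and a
localization that detects them would cost an energy proportional to the volume.
We therefore test for the presence of a species only where it is not expected.

\medskip
\textit{Step 1 (Labeling the cells):}
For a cell $z$ let $B_z$ be the block of 27 cells centered at $z$. Let
$0\le\theta_z\le1$ equal 1 on $z$, vanish outside $B_z$, and satisfy
$|\nabla\theta_z|^2\le C\theta_z$. Put
$\tilde n_i(z)=\sum_{\sigma(k)=i}\theta_z(x_k)$. Fix a smooth function $\Theta$
that equals 0 on $[0,\half]$ and $\pi/2$ on $[1,\infty)$.

By a {\it test} of species $i$ at $z$ we mean the splitting of a wave function
into its products with $\cos\Theta(\tilde n_i(z)/K)$ and
$\sin\Theta(\tilde n_i(z)/K)$. The first outcome is called {\it low} and
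implies $\tilde n_i(z)<K$. The second is called {\it high} and implies
$\tilde n_i(z)>K/2$. The IMS error of the test is at most
\begin{equation}\label{ims}
CK^{-2}\min\{\tilde n_i(z),K\}.
\end{equation}

Order the cells so that consecutive ones share a face, and give them labels 0,
1 or 2 in this order. At the cell $z$ let $i$ be the last nonzero label
assigned so far ($i=1$ if there is none), and let $j$ be the other species.
Test $j$ at $z$. If it is low, $z$ gets the label $i$. If it is high, test $i$
as well, and give $z$ the label $j$ if $i$ is low and the label 0 if $i$ is
high. This splits $\Psi$ into functions $\Psi_\lambda$, one for each labeling
$\lambda$, with $\sum_\lambda|\Psi_\lambda|^2=|\Psi|^2$. On the support of
$\Psi_\lambda$:
\begin{itemize}
\item a cell with label 1 or 2 has at most $K$ particles of the other species;
\item if $z$ has label 0, then $B_z$ has more than $K/2$ particles of each
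species.
\end{itemize}
By repeated use of the IMS formula, the energy of $\Psi$ is the sum of the
energies of the $\Psi_\lambda$, each diminished by the errors of just those
tests that led to $\lambda$. We estimate these terms for a fixed $\lambda$.

\medskip
\textit{Step 2 (Division into boxes):}
Let $\C$ be the set of cells $z$ such that $z$ has label 0 or $B_z$ contains
both labels 1 and 2. Select a maximal family of disjoint blocks $B_z$ with
$z\in\C$; it has at least $|\C|/125$ members. We divide $\Lambda$ into the
selected blocks, the cells of $\C$ outside these blocks, and the two domains
$D_1$, $D_2$ formed by the remaining cells with labels 1 and 2. We impose
Neumann conditions and drop the interaction between different regions. The
domains $D_1$ and $D_2$ do not touch, and hence $|\partial D_i|\le C|\C|$.

Let $I$ be the number of particles of species 2 in $D_1$ plus the number of
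particles of species 1 in $D_2$. If two tests were made at $z$, then $z$ or its
predecessor belongs to $\C$, or $z$ is the first cell. If only one test was
made, it concerned the species opposite to the label of $z$. In that case
either $B_z$ lies in $D_1$ or $D_2$, so that only particles counted by $I$
contribute to \eqref{ims}, or $z$ is within two steps of $\C$. The total IMS
error is therefore at most
\begin{equation}\label{imstot}
CK^{-1}(|\C|+1)+CK^{-2}I .
\end{equation}

\medskip
\textit{Step 3 (The gain in a selected block):}
We claim that in each selected block $B=B_z$ the energy, including the chemical
potentials, is at least
\begin{equation}\label{gain}
-\half\ell\nu^2|B|+c\,\ell\nu^2 .
\end{equation}
Let $n_1,n_2$ be the particle numbers in $B$. If $z$ has label 0, then
$t_1,t_2\ge c\delta$, so $W\ge c\delta^2$ and \eqref{gain} follows from
\eqref{box1}. Otherwise $B$ contains cells with both labels. If
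$n_1,n_2\le54K$, then $t_1+t_2\le\half$ by \eqref{delta}, so $W\ge1/8$ and
\eqref{box1} applies again.

There remains the case that, say, $n_1>54K$. The density $\rho_1$ of species 1
then has mass at most $K<n_1/54$ in a cell with label 2, while a constant
density would have mass $n_1/27$ there. By the Hoffmann-Ostenhof inequality
\cite{HO} and the Poincar\'e inequality, the kinetic energy of species 1 is at
least $\int_B|\nabla\sqrt{\rho_1}|^2\ge cn_1$. We drop all interactions of
species 1 and use \eqref{box1} for species 2. The result is the lower bound
\[
(c-\mu_1)n_1-(\half+\eps)\ell\nu^2|B| .
\]
Since $\mu_1\le C\nu$ and $n_1\ge\delta\ell\nu$, this implies \eqref{gain} for
small $\nu_0$.

\medskip
\textit{Step 4 (Summation):}
A single cell of $\C$ contributes at least $-(\half+\eps)\ell\nu^2$, by
\eqref{box1}. For $D_1$ and $D_2$ we use Lemma \ref{imp}. Together with
\eqref{P}, \eqref{imstot} and \eqref{gain} this gives the lower bound
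\[
-P|\Lambda|+\big((c-\eps)\ell\nu^2-o(\ell)-CK^{-1}\big)|\C|
+(c\nu-CK^{-2})I-CK^{-1}.
\]
For small $\eps$ and large $\ell$ it exceeds
$-P|\Lambda|+c\nu(|\C|+I)-CK^{-1}$.

If $\C$ is empty, all cells have the same label, and $I\ge1$ because both
species are present. Thus $|\C|+I\ge1$ in every case, and the term $CK^{-1}$
can be absorbed. A ball that contains particles of both species either contains
a particle counted by $I$ or meets a cell outside $D_1\cup D_2$. Hence
$\M_d\le C_d(|\C|+I)$, and summation over $\lambda$ gives \eqref{lowereq}.
\end{proof}

\subsection{The main theorems}

We first remove the assumption \eqref{range}. Suppose, e.g., that
$\mu_2<\mu_2'=\half\nu\sqrt{g_{22}}$. Raising $\mu_2$ to $\mu_2'$ lowers the
left side of \eqref{lowereq}. It does not change $P$, since \eqref{box1},
applied to each cell, gives
\[
G_2(\mu_2)\ge G_2(\mu_2')\ge-(\tfrac18+\eps)\ell\nu^2|\Lambda|>G_1 .
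\]
Thus \eqref{lowereq} holds for all small positive chemical potentials, and
Theorem \ref{thm1} is proved.

For Theorem \ref{thm2} we return to the original units. For small $p>0$ define
$\mu_i$ by $p_i(\mu_i)=p$, and let $\rho_i^*$ be a subgradient of $p_i$ at
$\mu_i$. Then $e_i(\rho_i^*)=\mu_i\rho_i^*-p$. By convexity,
$\rho_i^*\approx\sqrt{2p/g_{ii}}$ as $p\to0$. The subgradients form closed
intervals that increase with $p$ and leave no gaps. For small $\rho_1,\rho_2$
we can therefore choose a small $p$ and the $\rho_i^*$ such that
$\rho_1/\rho_1^*+\rho_2/\rho_2^*=1$. The expression in braces in \eqref{hull}
is at least
\begin{equation}\label{plane}
\mu_1\rho_1+\mu_2\rho_2-p
\end{equation}
for every $\alpha$, with equality for $\alpha=\rho_1/\rho_1^*$.

Placing the two species in two Dirichlet boxes with these volume fractions,
separated by corridors of width $R$, shows that $\limsup E/L^3$ is at most
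\eqref{plane}. On the other hand, \eqref{lowereq} gives
\[
\liminf\frac{E(N_1,N_2)-c_d\langle\M_d\rangle}{L^3}
\ge\mu_1\rho_1+\mu_2\rho_2-p .
\]
This proves \eqref{hull} and $\langle\M_d\rangle/L^3\to0$.

To leading order at low density, \eqref{plane} equals
$\half(\sqrt{g_{11}}\rho_1+\sqrt{g_{22}}\rho_2)^2$. If $\gamma<1$, the upper
bound $\half\sum g_{ij}\rho_i\rho_j$ of Lemma \ref{upper} (with
$\ell\sim(\rho_1+\rho_2)^{-1/2}$) is smaller by a fixed factor. This proves the
last assertion of Theorem \ref{thm2}.

\begin{rem}[Hard cores]
The bound \eqref{lowereq} persists when $v_{12}$ is increased, and the trial
state with two boxes does not involve $v_{12}$. By truncation, the results for
$\gamma>1$ therefore extend to unbounded $v_{12}$ of finite range, including a
hard core. Boundedness of $v_{11}$ and $v_{22}$ is used in Appendix A.
\end{rem}

\section{Conclusions}

At zero temperature and small fixed density, a mixture of two repulsive Bose
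gases with $a_{12}^2>a_{11}a_{22}$ consists of two pure phases, and its energy
is determined exactly by the energies of these phases. The proof does not use
Bose-Einstein condensation in the thermodynamic limit. It gives no numerical
value for the admissible densities, because Theorem \ref{local} rests on
compactness. We have not treated the borderline case $a_{12}^2=a_{11}a_{22}$,
unequal masses, or positive temperature.

\appendix
\setcounter{section}{1}
\setcounter{equation}{0}
\section*{Appendix A}

Here we prove Theorem \ref{local}. It suffices to take any sequence of data
$(\Lambda,D,\phi,Q)$ and minimizers $\Psi\ge0$ with $\ell\to\infty$, and to
prove the claim along a subsequence. We translate $Q$ to the origin. We may
assume that, in every bounded region, $D$ is eventually equal to a limit
$D_\infty$ and $\phi$ converges in $C^2$. The set $D_\infty$ lies in $\R^3$ or
in a fixed torus. The limits of $\phi$ and $w=w_\phi$ are denoted by the same
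letters.

On Fock space let $\HH=H_D+\sum_kw(x_k)-G(D,w)$, so that $\HH\ge0$ and
$\HH\Psi=0$. With the usual annihilation operators $a_x$ put
\[
b_x=\ell^{-1/2}a_x,\qquad \Psi_k=b_{x_1}\cdots b_{x_k}\Psi,\qquad
V(x)=\int v^\ell(x-y)a_y^*a_y\,dy .
\]
Note that $\int v^\ell=\|v\|_1/\ell$. In this appendix constants may depend on
$A$ and on the test functions, but not on $\ell$.

\medskip
\textit{Step 1 (Correlation functions):}
Singling out $k$ particles in the Schr\"odinger equation gives
\begin{equation}\label{tag}
\Big[\sum_{i=1}^k\big(-\nabla_i^2+w(x_i)+V(x_i)\big)
+\sum_{i<j\le k}v^\ell(x_i-x_j)+\HH\Big]\Psi_k=0 .
\end{equation}
Let $m_k$ be the maximum of $\int_{\bf Q}\|\Psi_k\|^2$ over all products
${\bf Q}=Q_1\times\dots\times Q_k$ of cells, with $m_0=1$. Test \eqref{tag}
with $\chi^2\Psi_k$, where $\chi$ is a cutoff equal to 1 on $\bf Q$. All the
potential terms except $w$ are nonnegative, so
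\begin{equation}\label{cacc}
\int_{\bf Q}\big(\|\nabla\Psi_k\|^2+\|V(x_k)^{1/2}\Psi_k\|^2
+\|\HH^{1/2}\Psi_k\|^2\big)\le C_km_k .
\end{equation}
The Neumann energy of $n$ particles in a cell is at least
$(1-o(1))gn^2/2\ell$ if $n/\ell$ is fixed \cite{LY}, and it is superadditive in
$n$. For every $\lambda$ it is therefore at least $\lambda n-C_\lambda\ell$.
The first two terms in \eqref{cacc} dominate $\ell^{-1}$ times the Neumann
energy of $\Psi_{k-1}$ in $Q_k$, integrated over the other $k-1$ cells. Hence
$\lambda m_k-C_\lambda m_{k-1}\le C_km_k$. Taking $\lambda=2C_k$, we find by
induction that each $m_k$ is bounded.

Equation \eqref{tag} and the Trotter formula also give, as in \cite{LS}, the
pointwise bound
$\|\Psi_k\|\le e^{k\|w\|_\infty}e^{\nabla_1^2+\dots+\nabla_k^2}\|\Psi_k\|$.
Summation over cells shows that the Sobolev inequality
$\|u\|_6\le C\|u\|_{H^1}$ holds in $D$ with a universal constant. The Neumann
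heat kernel at time 1 is thus at most $Ce^{-|x-y|}$ \cite[Ch.~3]{Da}.
Consequently
\begin{equation}\label{point}
\|\Psi_k(x_1,\dots,x_k)\|\le C_k\qquad\text{almost everywhere.}
\end{equation}

\medskip
\textit{Step 2 (The classical field):}
We use the Wigner measures of Ammari and Nier \cite{AN}. For
$\zeta\in C_c^\infty(D_\infty)$ let $\mathcal W=\exp(b^*(\zeta)-b(\zeta))$ and
$e_\zeta=\exp(\langle\psi,\zeta\rangle-\langle\zeta,\psi\rangle)$. Along a
subsequence there is a probability measure $\PP$ on $L^2_{\rm loc}(D_\infty)$,
with expectation $\EE$, such that
\begin{equation}\label{wig}
\langle\mathcal W\Psi,\Pi(b^*,b)\Psi\rangle\to
\EE\big[\bar e_\zeta\,\Pi(\bar\psi,\psi)\big]
\end{equation}
for every polynomial $\Pi$ in fields smeared with $L^2$ functions of bounded
support.

To construct $\PP$, take the Neumann eigenfunctions of the cells as a basis.
The coherent state distribution of finitely many modes has bounded moments of
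all orders, and a change of operator ordering costs $O(1/\ell)$. A diagonal
subsequence gives consistent limits, which define $\PP$. By \eqref{cacc},
\eqref{point} and Fatou's lemma, $\psi$ is locally in $H^1(D_\infty)$, and
$\EE\int_{Q'}(|\nabla\psi|^2+|\psi|^6)\le C$ for every cell $Q'$. By
\eqref{cacc}, the modes with eigenvalue above $p^2$ contribute $O(1/p)$ to the
local $L^2$ norm of $\Psi_k$, uniformly in $\ell$. Therefore \eqref{wig} also
holds if $\Pi$ contains factors $\int\theta\,b_x^*b_x$, with $\theta$ bounded
and of bounded support. Their limit is $\int\theta|\psi|^2$.

\medskip
\textit{Step 3 (The GP equation):}
Let $\eta\in H^1(D_\infty)$ be real, bounded and of bounded support, and let
$Z=\mathcal W\Psi$. Since $\HH\ge0$ and $\HH\Psi=0$,
\[
\|\HH^{1/2}a(\eta)\Psi\|^2\le\langle\Psi,[a(\eta),[\HH,a^*(\eta)]]\Psi\rangle
\le\int(|\nabla\eta|^2+w\eta^2)+2\int\eta^2\,v^\ell*\rho\le C .
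\]
Conjugation with $\mathcal W$ replaces $b_x$ by $b_x+\zeta(x)/\ell$. In the
vectors $\Psi$ and $b_x\Psi$, which have definite particle numbers, only the
number conserving terms of $\mathcal W^*\HH\mathcal W-\HH$ contribute, and they
are $O(1/\ell)$ by \eqref{point}. Hence
\begin{equation}\label{Z}
\|\HH^{1/2}Z\|+\|b_xZ\|+\|b_xb_yZ\|
+\int_{Q'}\big(\|\nabla b_xZ\|^2+\|\HH^{1/2}b_xZ\|^2\big)\le C .
\end{equation}
It follows that $\langle Z,\HH b(\eta)\Psi\rangle=O(\ell^{-1/2})$. Equation
\eqref{tag} with $k=1$ now gives
\begin{equation}\label{one}
\int(\nabla\eta\cdot\nabla+w\eta)\langle Z,b_y\Psi\rangle\,dy
+\iint\eta(y)\,\ell v^\ell(x-y)\,\Gamma(x,y)\,dx\,dy\to0,
\end{equation}
where $\Gamma(x,y)=\langle b_xZ,\Psi_2(x,y)\rangle$ is bounded. The first term
tends to $\EE[\bar e_\zeta\int(\nabla\eta\cdot\nabla\psi+w\eta\psi)]$, by weak
convergence in $H^1$.

In the second term the scattering length emerges from the two-particle
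equation, much as in \cite{ESY}. We may assume that $\eta$ vanishes near
$\partial D_\infty$, since a layer of thickness $\eps$ contributes $O(\eps)$.
Let $f_\ell$ be the scattering solution of $v^\ell$. Let $\kappa$ be a smooth
radial function that equals 1 for $|x|\le\half$ and 0 for $|x|\ge1$. For small
$r$ put
\[
h(x)=\ell\,(1-f_\ell(x))\,\kappa(x/r).
\]
Then $|h|\le C/|x|$ and $|\nabla h|\le C/|x|^2$, so that $\|h\|_2\le Cr^{1/2}$
and $\|h\|_1+\|\nabla h\|_1\le Cr$. Moreover, for large $\ell$,
\[
(-2\nabla^2+v^\ell)h=\ell v^\ell-U_r ,
\]
where $U_r$ is smooth, independent of $\ell$, supported in $|x|\le r$, and
satisfies $\int U_r=g$ and $\|U_r\|_1\le C$.

Test \eqref{tag}, for $k=2$, with $\eta(y)h(x-y)\,b_xZ$. We use \eqref{cacc},
\eqref{point} and \eqref{Z}, and note that \eqref{Z} implies
$\|V(y)^{1/2}b_xZ\|\le C$ for all $x,y$. By the Cauchy-Schwarz inequality the
terms with $w$, $V(x)$, $V(y)$ and $\HH$ are $O(\|h\|_2)$. So are the kinetic
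terms in which $h$ is not differentiated. In the other two kinetic terms we
insert
\[
\langle b_xZ,\nabla_x\Psi_2\rangle=\nabla_x\Gamma-\langle\nabla b_xZ,\Psi_2\rangle,
\qquad \langle b_xZ,\nabla_y\Psi_2\rangle=\nabla_y\Gamma ,
\]
and integrate by parts. Each gives $-\iint\eta\,(\nabla^2h)\,\Gamma$, up to
$O(\|\nabla h\|_1)$. Adding the term with $v^\ell$, we obtain
\[
\iint\eta(y)\,(\ell v^\ell-U_r)(x-y)\,\Gamma(x,y)\,dx\,dy=O(r^{1/2}),
\]
uniformly in $\ell$. By Step 2 the integral with $U_r$ converges to
\[
\EE\Big[\bar e_\zeta\iint\eta(y)U_r(x-y)|\psi(x)|^2\psi(y)\,dx\,dy\Big].
\]
Letting $r\to0$, we conclude from \eqref{one} that
\[
\EE\Big[\bar e_\zeta\int\big(\nabla\eta\cdot\nabla\psi+w\eta\psi
+g\eta|\psi|^2\psi\big)\Big]=0\qquad\text{for all }\zeta .
\]
A complex measure is determined by its Fourier transform, so the integral
vanishes almost surely. Taking a countable dense set of $\eta$, we see that
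$\psi$ solves \eqref{gp} almost surely. By Lemma \ref{liou}, $|\psi|\le\phi$.
The solutions with this bound are uniformly bounded in $H^1$ on each cell. They
form a compact subset of $L^2_{\rm loc}$, which contains the support of $\PP$.

\medskip
\textit{Step 4 (The field does not vanish):}
Let $\Omega$ be the component of $D_\infty$ that contains $Q$. Take
$\chi=(e^{-\kappa|x|}-\eps)_+$, with $\kappa$ and then $\eps$ small, and put
$\eta=\phi\chi1_\Omega$. Then $\eta>0$ on $Q$, and
\[
\int(|\nabla\eta|^2+w\eta^2)=\int_\Omega(\phi^2|\nabla\chi|^2-g\phi^4\chi^2)
=:-c_0<0 .
\]
Let $s=\int\eta^2|\psi|^2$ and $\hat s=\ell^{-1}\sum_k\eta(x_k)^2$, and let $F$
be a real polynomial. The function $F(\hat s)\Psi$ has
$\langle\HH\rangle=\int|\nabla F(\hat s)|^2\Psi^2=O(1/\ell)$. Add a particle
with wave function $\eta$. The expectation of $\HH$ is still nonnegative, and
in the limit this reads
\[
\EE\big[F(s)^2\,(\|v\|_1s-c_0)\big]\ge0 .
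\]
Since $s$ is bounded, the inequality extends to all continuous $F$. Therefore
$s\ge c_0/\|v\|_1$ almost surely.

\medskip
\textit{Step 5 (Removing the phase):}
Suppose that $s<s_*=\int\eta^2\phi^2$ with positive probability. Choose a
continuous $F$, supported below $s_*$, with $\EE F(s)^2>0$. Let $\mathcal K$ be
the support of the measure $F(s)^2d\PP$. It is compact, and $0<s<s_*$ on
$\mathcal K$. We claim that some element of $\mathcal K$ has constant phase on
$\Omega$. By Lemma \ref{liou} such an element has $s=0$ or $s=s_*$, which is a
contradiction.

To prove the claim, let $A_1,\dots,A_m$ be disjoint bounded subsets of $\Omega$
and put $z_j=\int_{A_j}e^{-|x|}\psi$. Since $\Psi\ge0$, \eqref{wig} implies
\[
\EE\big[F(s)^2z^\alpha\bar z^{\alpha'}\big]\ge0
\]
for all multi-indices $\alpha,\alpha'$, first for polynomial $F$ and then for
continuous $F$. We expand $|\sum z_j|^{2k}$ and keep only the terms with
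$\alpha=\alpha'$. There are at most $(k+1)^m$ of them, so the Cauchy-Schwarz
inequality gives
\[
\EE\Big[F(s)^2\Big|\sum_jz_j\Big|^{2k}\Big]
\ge(k+1)^{-m}\,\EE\Big[F(s)^2\Big(\sum_j|z_j|\Big)^{2k}\Big].
\]
As $k\to\infty$ this yields
$\max_{\mathcal K}|\sum z_j|\ge\max_{\mathcal K}\sum|z_j|$. Let the sets $A_j$
become finer and exhaust $\Omega$. Since $|\psi|\le\phi$, we obtain
\[
\max_{\mathcal K}\Big|\int_\Omega e^{-|x|}\psi\Big|
\ge\max_{\mathcal K}\int_\Omega e^{-|x|}|\psi| .
\]
A maximizer of the left side therefore has constant phase on $\Omega$, as
claimed.

Thus $s=s_*$, and hence $|\psi|=\phi$ on $Q$, almost surely. By Step 2,
$\rho/\ell$ converges weakly to $\phi^2$ on $Q$. By \eqref{cacc},
$\sqrt{\rho/\ell}$ is bounded in $H^1(Q)$, so the convergence is strong in
$L^1(Q)$. This completes the proof of Theorem \ref{local}.

\begin{thebibliography}{99}
\bibitem{PPW} S.B. Papp, J.M. Pino, C.E. Wieman, {\it Tunable miscibility in a
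dual-species Bose-Einstein condensate}, Phys. Rev. Lett. {\bf 101}, 040402 (2008)
\bibitem{HS} T.-L. Ho, V.B. Shenoy, {\it Binary mixtures of Bose condensates of
alkali atoms}, Phys. Rev. Lett. {\bf 77}, 3276 (1996)
\bibitem{T} E. Timmermans, {\it Phase separation of Bose-Einstein condensates},
Phys. Rev. Lett. {\bf 81}, 5718 (1998)
\bibitem{AC} P. Ao, S.T. Chui, {\it Binary Bose-Einstein condensate mixtures in
weakly and strongly segregated phases}, Phys. Rev. A {\bf 58}, 4836 (1998)
\bibitem{AR} A. Aftalion, J. Royo-Letelier, {\it A minimal interface problem
arising from a two component Bose-Einstein condensate via
$\Gamma$-convergence}, Calc. Var. PDE {\bf 52}, 165 (2015)
\bibitem{GM} M. Goldman, B. Merlet, {\it Phase segregation for binary mixtures
of Bose-Einstein condensates}, SIAM J. Math. Anal. {\bf 49}, 1947 (2017)
\bibitem{MNO} A. Michelangeli, P.T. Nam, A. Olgiati, {\it Ground state energy
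of mixture of Bose gases}, Rev. Math. Phys. {\bf 31}, 1950005 (2019)
\bibitem{dyson} F.J. Dyson, {\it Ground-state energy of a hard-sphere gas},
Phys. Rev. {\bf 106}, 20 (1957)
\bibitem{LY} E.H. Lieb, J. Yngvason, {\it Ground state energy of the low
density Bose gas}, Phys. Rev. Lett. {\bf 80}, 2504 (1998)
\bibitem{FS} S. Fournais, J.P. Solovej, {\it The energy of dilute Bose gases},
Ann. of Math. {\bf 192}, 893 (2020)
\bibitem{BBCOS} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, B. Schlein,
{\it Lee-Huang-Yang energy for dilute Bose gases: an upper bound for general
potentials}, arXiv:2609.25314
\bibitem{Ol} M. Olivieri, preprint on the second order expansion of the energy
of a dilute two-component Bose gas (2025)
\bibitem{EL} E. Eisenberg, E.H. Lieb, {\it Polarization of interacting bosons
with spin}, Phys. Rev. Lett. {\bf 89}, 220403 (2002)
\bibitem{Ru} D. Ruelle, {\it Statistical Mechanics: Rigorous Results},
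Benjamin, 1969
\bibitem{Ro} D.W. Robinson, {\it The Thermodynamic Pressure in Quantum
Statistical Mechanics}, Springer, 1971
\bibitem{LSY} E.H. Lieb, R. Seiringer, J. Yngvason, {\it Bosons in a trap: a
rigorous derivation of the Gross-Pitaevskii energy functional}, Phys. Rev. A
{\bf 61}, 043602 (2000); arXiv:math-ph/9908027
\bibitem{BO} H. Brezis, L. Oswald, {\it Remarks on sublinear elliptic
equations}, Nonlinear Anal. {\bf 10}, 55 (1986)
\bibitem{Le} M. Lewin, {\it Geometric methods for nonlinear many-body quantum
systems}, J. Funct. Anal. {\bf 260}, 3535 (2011)
\bibitem{BLM} S. Boucheron, G. Lugosi, P. Massart, {\it Concentration
Inequalities}, Oxford University Press, 2013
\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux, {\it Analysis and Geometry of
Markov Diffusion Operators}, Springer, 2014
\bibitem{HO} M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, {\it ``Schr\"odinger
inequalities'' and asymptotic behavior of the electron density of atoms and
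molecules}, Phys. Rev. A {\bf 16}, 1782 (1977)
\bibitem{LS} E.H. Lieb, R. Seiringer, {\it Derivation of the Gross-Pitaevskii
equation for rotating Bose gases}, Commun. Math. Phys. {\bf 264}, 505 (2006)
\bibitem{Da} E.B. Davies, {\it Heat Kernels and Spectral Theory}, Cambridge
University Press, 1989
\bibitem{AN} Z. Ammari, F. Nier, {\it Mean field limit for bosons and infinite
dimensional phase-space analysis}, Ann. Henri Poincar\'e {\bf 9}, 1503 (2008)
\bibitem{ESY} L. Erd\H{o}s, B. Schlein, H.-T. Yau, {\it Derivation of the
Gross-Pitaevskii equation for the dynamics of Bose-Einstein condensate}, Ann.
of Math. {\bf 172}, 291 (2010)
\end{thebibliography}
\end{document}
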